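\documentclass[reqno]{amsart}
\usepackage[a4paper,hmarginratio={1:1},vmarginratio={1:1}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scalar}[1]{\langle #1 \rangle}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
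\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title[Lee--Yang property of imaginary chaos]{The Lee--Yang property of imaginary chaos and universality of the planar Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the imaginary chaos $e^{i\beta\Gamma}$ of the planar Gaussian free field has the Lee--Yang property for every $\beta\in(0,\sqrt2)$. This follows from an algebraic statement: for $0<s\le 2$ and any finite set of points in the plane, the generating polynomial of its $n$-point subsets, weighted by $\prod_{i<j}|x_i-x_j|^s$, is stable. In other words, every planar Coulomb gas at or above the temperature of the Ginibre ensemble is strongly Rayleigh. We deduce that, in this whole range of temperatures, the microscopic bulk statistics of the one-component plasma converge to a point process that does not depend on the confining potential. The limit is mixing, and its number of points in a large domain is asymptotically Gaussian with variance proportional to the perimeter. To prove stability, we start from the determinantal case $s=2$ and lower the exponent by filling the plane with small conductors built from particles of the gas itself.
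\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Consider a zero boundary Gaussian free field $\Gamma$ in a bounded simply connected domain $D\subset\C$, whose covariance $G_D(x,y)$ behaves like $-\log|x-y|$ near the diagonal. Given $\beta\in(0,\sqrt2)$, its imaginary chaos is the random distribution
\[
\mu=\lim_{\eps\to0}\eps^{-\beta^2/2}e^{i\beta\Gamma_\eps},
\]
with $\Gamma_\eps$ denoting circle averages. We write $\mu^*$ for the chaos of the whole-plane field, with an independent uniform global phase. Put $\mu^{+1}=\mu$ and $\mu^{-1}=\bar\mu$. For distinct points $x_i$ and signs $q_i\in\{\pm1\}$, the correlation functions are
\begin{equation}\label{E:corr}
\E\prod_i\mu^{q_i}(x_i)=\prod_i\CR(x_i,D)^{-\beta^2/2}\prod_{i<j}e^{-\beta^2q_iq_jG_D(x_i,x_j)},
\end{equation}
where $\CR$ is the conformal radius. For $\mu^*$ the right-hand side becomes
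\begin{equation}\label{E:corr*}
\one_{\{\sum_i q_i=0\}}\prod_{i<j}|x_i-x_j|^{\beta^2q_iq_j}.
\end{equation}
The Laplace transform of the chaos is thus the partition function of the two-component plasma at inverse temperature $\beta^2$, or equivalently of the sine-Gordon model.

Imaginary chaos was constructed and studied in \cite{LRV,JSW}; the second paper also identifies $\Re\mu$ at $\beta=1/\sqrt2$ with the critical XOR-Ising field. The chaos has a smooth density \cite{AJJ} and determines the underlying field \cite{AJ}. Aru, Baverez, Jego and Junnila \cite{ABJJ} showed that on small scales it resembles a noise. Several of their results rest on the growth of the moments of $\mu^*$, which is known from the theory of the two-component plasma \cite{LSZ}.

The present paper is about the zeros of the Laplace transform. Locating them leads to a structural property of all planar Coulomb gases at high temperature, and this property settles two long-standing questions on the one-component plasma in that regime. We now describe the results.

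\subsection{The Lee--Yang property}

The question whether imaginary chaos satisfies a Lee--Yang theorem, as the XY model does \cite{LiSo}, was taken up by Newman and Wu \cite{NW}. They showed that the Lee--Yang property forces sub-Gaussian tails, and concluded that it fails for the chaos when $\beta\in(1,\sqrt2)$. As far as we can tell, this conclusion rests on the tail exponent $2/\beta^2$ printed in the appendix of \cite{LSZ}, which was corrected to $4/\beta^2$ in \cite[Appendix B]{ABJJ}. With the correct exponent the obstruction disappears. We show that the property in fact holds for all $\beta$.

\begin{theorem}[Lee--Yang property]\label{T:LY}
Let $\beta\in(0,\sqrt2)$ and $|\alpha|\le\pi/2$. Let $f_1,\dots,f_m$ be nonnegative bounded measurable functions with compact support in $D$. If all $z_j$ and $w_j$ have positive real part, then
\begin{equation}\label{E:LY}
\E\exp\Big(\sum_{j=1}^m z_je^{i\alpha}\mu(f_j)+w_je^{-i\alpha}\overline{\mu(f_j)}\Big)\ne0 .
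\end{equation}
The same holds for $\mu^*$, with $D$ replaced by $\C$.
\end{theorem}

In particular, for $f\ge0$ the function $\E e^{z\Re\mu(f)}$ has no zeros in $\{\Re z>0\}$. The Laplace transforms of the symmetric variables $\Im\mu(f)$ and $\Re\mu^*(f)$ vanish only on the imaginary axis. This gives a comparison with Gaussian noise in which no constant is lost.

\begin{corollary}\label{C:product}
For $f$ as in Theorem \ref{T:LY} there is a summable sequence $\lambda_j\ge0$ such that
\[
\sum_{N\ge0}\frac{z^N}{(N!)^2}\E|\mu^*(f)|^{2N}=\prod_j(1+\lambda_jz).
\]
Moreover, for all $N\ge1$ and $t\in\R$,
\[
\E|\mu^*(f)|^{2N}\le N!\,\big(\E|\mu^*(f)|^2\big)^N
\qquad\text{and}\qquad
\E e^{t\Im\mu(f)}\le e^{t^2\Var(\Im\mu(f))/2}.
\]
\end{corollary}

\subsection{Stability and negative dependence}

From now on $s$ denotes the inverse temperature. It equals $\beta^2$ in the application to the chaos, and it is the parameter called $\beta$ in random matrix theory. Write $\Delta(x)=\prod_{i<j}(x_i-x_j)$ and, for a possibly complex measure $\nu$ on $\C$,
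\[
Z_n(\nu)=\frac1{n!}\int_{\C^n}|\Delta(x)|^s\,\nu^{\otimes n}(dx),\qquad Z_0(\nu)=1.
\]
Call a positive measure \emph{$n$-admissible} if it integrates $(1+|x|)^{s(n-1)}$. Then $Z_n(\nu)$ is finite, because $|\Delta(x)|\le\prod_i(1+|x_i|)^{n-1}$. If also $Z_n(\nu)>0$, the \emph{Coulomb gas} $X_n^\nu$ is the random $n$-point set with law proportional to $|\Delta|^s\nu^{\otimes n}$. We write $X(A)$ for the number of points of $X$ in $A$.

A polynomial is \emph{stable} if it does not vanish when all its variables have positive imaginary part. The following theorem is the source of all the other results.

\begin{theorem}[Stability]\label{T:stable}
Let $0<s\le2$ and let $\nu_1,\dots,\nu_m$ be $n$-admissible measures on $\C$. Then the polynomial $Z_n(z_1\nu_1+\dots+z_m\nu_m)$ is stable or identically zero. In particular, for distinct $x_1,\dots,x_k\in\C$ and $n\le k$, the polynomial
\begin{equation}\label{E:poly}
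\sum_{S\subset\{1,\dots,k\},\,|S|=n}\ \prod_{\substack{i,i'\in S\\ i<i'}}|x_i-x_{i'}|^s\ \prod_{i\in S}z_i
\end{equation}
is stable.
\end{theorem}

Random subsets with a stable generating polynomial are called \emph{strongly Rayleigh}; their theory is due to Borcea, Br\"and\'en and Liggett \cite{BBL}. For $s=2$ the gas is determinantal and the theorem is classical. For $s=1$ and real points, it follows from Purbhoo's theorem on the totally nonnegative Grassmannian \cite{Pur}. For general $s\le2$, the polynomial \eqref{E:poly} was known to be log-concave \cite{ALOV,BH}. That weaker property implies neither a Lee--Yang theorem nor negative correlations.

A point process is \emph{negatively associated} if $\Cov(F,G)\le0$ whenever $F,G$ are bounded increasing functions of its restrictions to two disjoint Borel sets. We write $X\preceq Y$ if there is a coupling in which $X\subset Y$.

\begin{corollary}[Negative dependence]\label{C:NA}
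Let $0<s\le2$.
\begin{enumerate}
\item[(i)] Every Coulomb gas $X_n^\nu$ is negatively associated. For every Borel set $A$, the count $X_n^\nu(A)$ is distributed as a sum of independent Bernoulli variables.
\item[(ii)] Let $\nu\ne0$ be absolutely continuous and $(n+d)$-admissible, and let $p\ne0$ be a polynomial of degree at most $d$. Then $X_n^{|p|^s\nu}\preceq X_{n+d}^\nu$.
\end{enumerate}
\end{corollary}

Part (i) covers the $\beta$-ensembles with $\beta\le2$ on the line and on the circle, with any potential.

\begin{remark}
The range of $s$ in Theorem \ref{T:stable} cannot be extended beyond $2$. For $n=2$, give weight $z$ to the points $\pm1$ and weight $1$ to $\pm i$. Then \eqref{E:poly} becomes $2^s(z^2+1)+4\cdot2^{s/2}z$, which has nonreal roots as soon as $s>2$.
\end{remark}

\begin{remark}
The idea of the proof comes from electrostatics. Stability is preserved if we add particles, confine a prescribed number of them to each of several circles, and integrate them out. A circle carrying many particles acts as a conductor. A fine suspension of conductors acts as a dielectric, which divides the Coulomb interaction by a constant larger than one. We arrange the conductors as in the coated sphere construction of Hashin and Shtrikman \cite{HS}, for which this constant is explicit.
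\end{remark}

\subsection{Bulk universality}

Let $V:\C\to\R\cup\{+\infty\}$ be lower semicontinuous, finite on a set of positive area, and such that $\liminf_{|x|\to\infty}V(x)/\log|x|^2>1$. The \emph{one-component plasma} $X_{N,V}$ is the Coulomb gas with $N$ points and reference measure $e^{-sNV(x)/2}dx$. Let $\sigma_V$ be the equilibrium measure, that is, the probability measure minimising $-\iint\log|x-y|\,d\sigma\,d\sigma+\int V\,d\sigma$. We call $x_*$ a \emph{bulk point} if it lies in the interior of $\supp\sigma_V$, if $V$ is $C^2$ near $x_*$, and if
\[
\rho_*:=\nabla^2V(x_*)/4\pi>0,
\]
where $\nabla^2$ is the Laplacian. Finally, let $\gamma(x)=e^{-s\pi|x|^2/2}$. We use the same letter for a density and for the corresponding measure.

\begin{theorem}[Bulk universality]\label{T:univ}
Let $0<s\le2$.
\begin{enumerate}
\item[(i)] The gases $X_n^\gamma$ can be coupled so that $X_1^\gamma\subset X_2^\gamma\subset\cdots$. Their union $\Gc_s$ is a locally finite point process of intensity $1$, whose law is invariant under the isometries of the plane.
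\item[(ii)] Let $x_*$ be a bulk point of $V$ and let $x_N\to x_*$. Then
\[
\sqrt{N\rho_*}\,(X_{N,V}-x_N)\longrightarrow\Gc_s
\]
in total variation on every bounded Borel set.
\end{enumerate}
\end{theorem}

For $s=2$ the limit is the Ginibre process \cite{Gin}, and its universality was proved through Bergman kernel asymptotics \cite{Ber,AHM}. For general $s$ there are a large deviation principle for spatially averaged local statistics \cite{LS17}, central limit theorems for smooth linear statistics \cite{LS18,BBNY}, and tightness of the local process \cite{AS,Tho}. Subsequential limits are studied in \cite{Leb24}; see \cite{Ser} for a survey. To our knowledge, convergence of the local process was not known for any fixed $s\ne2$, even for the quadratic potential.

The point of the proof is that stability gives the one-point function of the gas the monotonicity properties of a Bergman kernel. We can then follow the scheme that Berman \cite{Ber} used for $s=2$: a local upper bound, matched by a lower bound coming from peak polynomials. Stochastic domination upgrades this to convergence of the whole process.

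\subsection{Fluctuations of the number of points}

It has been predicted since \cite{MY,JLM} that the number of particles of the plasma in a large region is Gaussian, with variance of the order of the perimeter. For $s\neq 2$, the best upper bound we know of is Lebl\'e's hyperuniformity theorem \cite{Leb21}. It holds at all temperatures and improves on the area by a logarithmic factor. We obtain the full prediction for $s\le2$.

\begin{theorem}[Perimeter law]\label{T:number}
Let $0<s\le2$. The process $\Gc_s$ is mixing. Its two-point function is $1-\kappa(x-y)$, where $\kappa$ is radial and
\[
0\le\kappa\le1,\qquad\int_\C\kappa(u)\,du=1,\qquad\int_\C|u|^2\kappa(u)\,du\le\frac4{s\pi}.
\]
For every bounded domain $\Omega$ with $C^1$ boundary,
\[
\lim_{R\to\infty}\frac{\Var\Gc_s(R\Omega)}R=\frac{\Per(\Omega)}\pi\int_\C|u|\,\kappa(u)\,du\in(0,\infty).
\]
Moreover, the Kolmogorov distance between the standardised variable $\Gc_s(R\Omega)$ and a standard Gaussian is $O(R^{-1/2})$.
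\end{theorem}

The sign of $\kappa$ agrees with Jancovici's expansion around $s=2$, which indicates that the two-point function starts to oscillate when $s$ exceeds $2$ \cite{Jan}. Our method says nothing about universality or the perimeter law for $s>2$.

\subsection{Organisation of the paper}

\begin{itemize}
\item Section \ref{S:prelim} collects the standard tools.
\item Section \ref{S:stable} contains the main argument, the proof of Theorem \ref{T:stable}.
\item Section \ref{S:LY} returns to imaginary chaos and proves Theorem \ref{T:LY} and Corollary \ref{C:product}.
\item Section \ref{S:NA} proves Corollary \ref{C:NA} and comparison inequalities for one-point functions.
\item Sections \ref{S:univ} and \ref{S:number} prove Theorems \ref{T:univ} and \ref{T:number}.
\end{itemize}

\section{Preliminaries}\label{S:prelim}

\subsection{Stable polynomials}

We use Hurwitz's theorem in the following form: on a connected open subset of $\C^m$, a locally uniform limit of holomorphic functions without zeros has no zeros or vanishes identically. Together with the Gauss--Lucas theorem, it shows that the class of polynomials that are stable or zero is closed under the following operations (see \cite[Lemma 2.4]{Wag}):
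\begin{itemize}
\item locally uniform limits;
\item partial derivatives;
\item setting a variable equal to a real number;
\item replacing the variables by nonnegative linear combinations of new variables.
\end{itemize}
In particular, it is closed under extracting the coefficient of a power of one variable. A homogeneous stable polynomial also has no zeros when all variables have positive real part.

We will use one theorem on strongly Rayleigh measures, \cite[Theorem 4.9]{BBL}: if $S$ is a random subset of a finite set and $\E\prod_{i\in S}z_i$ is stable, then $S$ is negatively associated.

The determinantal case of Theorem \ref{T:stable} is well known. We recall the proof.

\begin{lemma}\label{L:two}
Theorem \ref{T:stable} holds for $s=2$.
\end{lemma}

\begin{proof}
Let $v(y)=(1,y,\dots,y^{n-1})^{\mathsf T}$. The matrices $A_j=\int v(y)v(y)^*\,\nu_j(dy)$ are positive semidefinite, and Andr\'eief's identity gives $Z_n(\sum z_j\nu_j)=\det(\sum z_jA_j)$. Suppose that all $\Im z_j>0$ and that $\sum z_jA_ju=0$ for some $u\ne0$. Then $\sum(\Im z_j)\,u^*A_ju=0$. Hence $A_ju=0$ for every $j$, and the determinant vanishes identically.
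\end{proof}

\subsection{From finite sets to general measures}

Let $\nu\neq0$ be a finite positive measure of mass $|\nu|$. Sample independent points $\omega_1,\omega_2,\dots$ from $\nu/|\nu|$ and put $\nu^{(M)}=\frac{|\nu|}M\sum_{i\le M}\delta_{\omega_i}$.

\begin{lemma}\label{L:sample}
Let $\Psi$ be integrable for $\nu^{\otimes n}$ and vanish whenever two of its arguments coincide. Then $\int\Psi\,d(\nu^{(M)})^{\otimes n}\to\int\Psi\,d\nu^{\otimes n}$ almost surely and in $L^1$. If $\Psi\ge0$, the expectation of the left-hand side is at most the right-hand side.
\end{lemma}

\begin{proof}
Only terms with distinct indices contribute. So the left-hand side is a $U$-statistic with mean $\int\Psi\,d\nu^{\otimes n}$, multiplied by $M(M-1)\cdots(M-n+1)/M^n$. The claim follows from the law of large numbers for $U$-statistics.
\end{proof}

\subsection{Circular ensembles}

Let $\ell$ be the uniform probability measure on the unit circle, and let $\E_M$ denote expectation for the gas $X_M^\ell=\{e^{i\theta_1},\dots,e^{i\theta_M}\}$. Dyson's integral states that
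\begin{equation}\label{E:Dyson}
Z_M(\ell)=\frac{(sM/2)!}{M!\,((s/2)!)^M}.
\end{equation}
We also need the strong Szeg\H{o} theorem.

\begin{lemma}\label{L:Szego}
Let $F(\theta)=\sum_{l\ne0}\hat F_le^{il\theta}$ be real-valued and real-analytic. For every $s>0$,
\[
\lim_{M\to\infty}\E_M\exp\Big(\sum_{p=1}^MF(\theta_p)\Big)=\exp\Big(\frac2s\sum_{l\ge1}l|\hat F_l|^2\Big).
\]
For $s=2$ the expectation is nondecreasing in $M$, and hence bounded by its limit.
\end{lemma}

For $s=2$ see \cite[Chapter 6]{Sim}. The monotonicity holds because the ratio of two consecutive Toeplitz determinants is the squared norm of a monic polynomial in $L^2(e^F\ell)$, which is at least $1$ by Jensen's inequality. For general $s$ see \cite{Joh,Lam,CJ}. That case is used only for the Dirichlet boundary condition in Section \ref{S:LY}.

\subsection{Moments of imaginary chaos}

For bounded $f$ with compact support, mixed moments of the chaos are obtained by integrating \eqref{E:corr} or \eqref{E:corr*}, and
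\begin{equation}\label{E:moments}
\E|\mu(f)|^{2N}\le C^NN^{\beta^2N/2},\qquad\E|\mu^*(f)|^{2N}\le C^NN^{\beta^2N/2}.
\end{equation}
See \cite[Theorem 1.3 and Section 3.2]{JSW} and \cite[Proposition 1.1]{LSZ}. As $\beta^2<2$, all exponential moments are finite.

\section{Stability: proof of Theorem \ref{T:stable}}\label{S:stable}

Fix distinct points $x_1,\dots,x_k$, an integer $n\le k$ and a number $a\in(0,1)$. Let $B_j=B(c_j,r_j)$, $1\le j\le J$, be open discs whose closures are disjoint and contain none of the $x_i$, and let $U$ be their union. The conductors will be the smaller circles $\partial B(c_j,ar_j)$. We first introduce the operators that describe their response.

View $L^2(\C)$ as a \emph{real} Hilbert space with scalar product $\scalar{g,h}=\frac1\pi\Re\int g\bar h$. Let $H$ be the subspace of functions that are holomorphic on $U$ and vanish outside $U$. The functions
\[
e_{jl}(y)=\sqrt l\,r_j^{-l}(y-c_j)^{l-1}\one_{B_j}(y),\qquad 1\le j\le J,\quad l\ge1,
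\]
together with the $ie_{jl}$, form an orthonormal basis of $H$. Let $\Lambda$ be the complex-linear operator on $H$ with $\Lambda e_{jl}=a^le_{jl}$. It is symmetric and trace class, and $\|\Lambda\|=a$.

The Beurling transform
\[
\Bc h(y)=-\frac1\pi\,\mathrm{p.v.}\!\int_\C\frac{h(y')}{(y-y')^2}\,dy'
\]
is an isometry of $L^2(\C)$ that maps $\bar\partial\phi$ to $\partial\phi$ whenever $\nabla\phi\in L^2$ \cite[Chapter 4]{AIM}. For $g\in H$ put $Tg=-\one_U\Bc\bar g$. Taking $\phi=\bar y^l$ inside the unit disc and $\phi=y^{-l}$ outside, and rescaling, we see that $\Bc\overline{e_{jl}}$ vanishes on $B_j$. Therefore
\begin{equation}\label{E:T}
Tg(y)=\frac1\pi\sum_{j'\ne j}\int_{B_{j'}}\frac{\overline{g(y')}}{(y-y')^2}\,dy',\qquad y\in B_j.
\end{equation}
So $T$ is a symmetric real-linear operator on $H$ with $\|T\|\le1$. It is the Grunsky operator of $U$; the same kind of operator appears in the Szeg\H{o} theorem on a Jordan curve \cite{CJ}. Since $\|\Lambda T\Lambda\|\le a^2<1$, we may define
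\[
g_i(y)=\frac{\one_U(y)}{y-x_i}\in H,\qquad R_{ii'}=\scalar{\Lambda g_i,(1-\Lambda T\Lambda)^{-1}\Lambda g_{i'}}.
\]

The proof has two steps. The first says that conductors preserve stability.

\begin{proposition}\label{P:conductors}
For every $U$ as above, the polynomial
\begin{equation}\label{E:screened}
\sum_{|S|=n}\ \prod_{\substack{i,i'\in S\\i<i'}}\Big(|x_i-x_{i'}|^2e^{2R_{ii'}}\Big)\prod_{i\in S}z_i
\end{equation}
is stable.
\end{proposition}

The second identifies the interaction induced by a fine packing.

\begin{proposition}\label{P:homog}
One can choose $U=U_L$ so that, for all $i\ne i'$, as $L\to\infty$,
\[
R_{ii'}=\frac{2a^2}{1+a^2}\log\frac L{|x_i-x_{i'}|}+o(1).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:stable}]
By Lemma \ref{L:two} we may assume $s<2$. Choose $a\in(0,1)$ such that
\[
s=2-\frac{4a^2}{1+a^2}.
\]
Take $U=U_L$ and divide \eqref{E:screened} by $L^{(2-s)n(n-1)/2}$. By Proposition \ref{P:homog} the result converges to the nonzero polynomial \eqref{E:poly}, which is therefore stable.

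This proves the theorem for finitely supported measures, since $Z_n(\sum z_j\nu_j)$ is then zero or is obtained from \eqref{E:poly} by a nonnegative linear substitution. In general, write $\nu_j=f_j\nu$ with $\nu=\sum\nu_j$. By Lemma \ref{L:sample}, the coefficients of $Z_n(\sum z_jf_j\nu^{(M)})$ converge almost surely to those of $Z_n(\sum z_j\nu_j)$.
\end{proof}

\subsection{Proof of Proposition \ref{P:conductors}}

In this subsection all gases have exponent $2$. Let $M\ge1$. Let $\nu_j$ be the measure on $\partial B(c_j,ar_j)$ with density $\prod_{j'\ne j}|y-c_{j'}|^{-2M}$ with respect to the uniform measure. By Lemma \ref{L:two}, the polynomial $Z_{n+JM}(\sum_iz_i\delta_{x_i}+\sum_j\zeta_j\nu_j)$ is stable. Extracting the coefficient of $\prod_j\zeta_j^M$, we find that
\begin{equation}\label{E:extract}
\sum_{|S|=n}\prod_{i\in S}z_i\int|\Delta(x_S,y)|^2\prod_{j=1}^J\prod_{p=1}^M\nu_j(dy_{jp})
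\end{equation}
is stable. Here $x_S=(x_i)_{i\in S}$.

\smallskip
\emph{Rewriting the integral.} Write $y_{jp}=c_j+ar_je^{i\theta_{jp}}$ and
\[
\xi_{jl}=\frac1{\sqrt l}\sum_{p=1}^Me^{il\theta_{jp}},\qquad\Xi=\sum_{j,l}a^l\,\overline{\xi_{jl}}\,e_{jl}\in H.
\]
If $G$ is holomorphic near $\overline{B_j}$, then
\begin{equation}\label{E:reproduce}
\sum_{p=1}^M\big(G(y_{jp})-G(c_j)\big)=\frac1\pi\int_{B_j}G'\,\overline\Xi.
\end{equation}
Indeed, both sides equal $a^l\xi_{jl}$ when $G'=e_{jl}$. Applying \eqref{E:reproduce} to a branch of $\log(y-x_i)$ gives
\[
\prod_{j,p}|y_{jp}-x_i|^2=b_i\,e^{2\scalar{g_i,\Xi}},\qquad b_i=\prod_j|c_j-x_i|^{2M}.
\]
Next apply it in both variables to a branch of $\log(y-y')$ on $B_j\times B_{j'}$, whose mixed derivative is $(y-y')^{-2}$. By \eqref{E:T},
\[
\prod_{j<j'}\prod_{p,p'}\left|\frac{(y_{jp}-y_{j'p'})(c_j-c_{j'})}{(y_{jp}-c_{j'})(c_j-y_{j'p'})}\right|^2=e^{\scalar{T\Xi,\Xi}}.
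\]
The denominators on the left are exactly the factors supplied by the densities of the $\nu_j$. Hence, with $g_S=\sum_{i\in S}g_i$ and a constant $C_M>0$ independent of $S$, the integral in \eqref{E:extract} equals
\[
C_M\prod_{i\in S}b_i\cdot|\Delta(x_S)|^2\,I_M(S),\qquad I_M(S)=\E\exp\big(2\scalar{g_S,\Xi}+\scalar{T\Xi,\Xi}\big).
\]
Under $\E$, the angles on the $J$ circles form independent circular ensembles with $M$ points. Rescaling the variables, we conclude that
\begin{equation}\label{E:IM}
\sum_{|S|=n}|\Delta(x_S)|^2I_M(S)\prod_{i\in S}z_i\quad\text{is stable.}
\end{equation}

\smallskip
\emph{The limit $M\to\infty$.} Let $\eta$ be the cylindrical Gaussian vector of $H$ whose real coordinates are independent with variance $1/2$. If $h$ is a finite complex combination of the $e_{jl}$, Lemma \ref{L:Szego} gives
\begin{equation}\label{E:subgauss}
\E e^{2\scalar{h,\Xi}}\uparrow e^{\|\Lambda h\|^2}=\E e^{2\scalar{h,\Lambda\eta}}.
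\end{equation}
Expanding this bound to second order shows that $\E|\xi_{jl}|^2\le1$. So $\Xi$ is tight in $H$, and it converges in law to $\Lambda\eta$.

To get uniform integrability, fix $\lambda\in(1,a^{-2})$. Let $\Pi$ be the projection on finitely many coordinates, and take $\eta$ independent of $\Xi$. By \eqref{E:subgauss},
\[
\E e^{\lambda\|\Pi\Xi\|^2}=\E e^{2\sqrt\lambda\scalar{\Pi\eta,\Xi}}\le\E e^{\lambda\|\Lambda\Pi\eta\|^2}\le\prod_{l\ge1}(1-\lambda a^{2l})^{-J}<\infty.
\]
By monotone convergence the same bound holds for $\E e^{\lambda\|\Xi\|^2}$, uniformly in $M$. The exponent in $I_M(S)$ is a continuous function of $\Xi$, bounded by $\|\Xi\|^2+2\|g_S\|\|\Xi\|$. Since $\lambda>1$, we may pass to the limit and compute a Gaussian integral:
\begin{align*}
\lim_{M\to\infty}I_M(S)&=\E\exp\big(2\scalar{g_S,\Lambda\eta}+\scalar{T\Lambda\eta,\Lambda\eta}\big)\\
&=\det(1-\Lambda T\Lambda)^{-1/2}\exp\scalar{\Lambda g_S,(1-\Lambda T\Lambda)^{-1}\Lambda g_S}.
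\end{align*}
The determinant is positive and independent of $S$. The last exponent is $\sum_{i\in S}R_{ii}+2\sum_{i<i'\in S}R_{ii'}$. Let $M\to\infty$ in \eqref{E:IM} and absorb the factors $e^{R_{ii}}$ into the variables. This proves the proposition. \qed

\subsection{Proof of Proposition \ref{P:homog}}

We show that the $g_i$ are approximate eigenvectors of both $\Lambda$ and $T$. Implicit constants depend only on $a$ and on the points $x_i$. For large $L$ let
\[
\Omega_L=B(0,L)\setminus\bigcup_i\overline{B(x_i,1/L)}.
\]
By Vitali's covering theorem, there are finitely many discs of radius at most $L^{-4}$, with disjoint closures contained in $\Omega_L$, whose union $U=U_L$ satisfies $|\Omega_L\setminus U|\le L^{-4}$.

On $U$ we have $|g_i'|\le L^2$, so $|g_i-g_i(c_j)|\le L^{-2}$ on $B_j$. The operator $\Lambda-a$ has norm at most $1$ and annihilates functions that are constant on each disc. Since $|U|\le\pi L^2$,
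\begin{equation}\label{E:Lambda}
\|\Lambda g_i-ag_i\|\le L^{-1}.
\end{equation}

Consider the real, compactly supported Lipschitz function
\[
\phi_i(y)=2\log\frac{\min\{L,\max\{1/L,|y-x_i|\}\}}L,\qquad\partial\phi_i(y)=\frac{\one_{\{1/L<|y-x_i|<L\}}}{y-x_i}.
\]
The functions $g_i$ and $\partial\phi_i$ differ only on three sets. The set $\Omega_L\setminus U$ contributes $O(L^{-2})$ to $\|g_i-\partial\phi_i\|^2$, and so do the discs $B(x_{i'},1/L)$ with $i'\neq i$. The symmetric difference of $B(0,L)$ and $B(x_i,L)$ contributes $O(L^{-1})$. Thus
\begin{equation}\label{E:gphi}
\|g_i-\partial\phi_i\|=O(L^{-1/2}),\qquad\|g_i\|=O(\sqrt{\log L}).
\end{equation}
As $\phi_i$ is real, $\Bc\,\overline{\partial\phi_i}=\Bc\bar\partial\phi_i=\partial\phi_i$. Since $\Bc$ is an isometry,
\begin{equation}\label{E:Teig}
\|Tg_i+g_i\|\le\|\Bc\bar g_i-g_i\|\le2\|g_i-\partial\phi_i\|=O(L^{-1/2}).
\end{equation}

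By \eqref{E:Lambda} and \eqref{E:Teig}, $(1-\Lambda T\Lambda)g_i=(1+a^2)g_i+O(L^{-1/2})$ in $H$. The inverse of $1-\Lambda T\Lambda$ has norm at most $(1-a^2)^{-1}$, whatever $U$ is. Using \eqref{E:gphi} we obtain
\[
R_{ii'}=\frac{a^2}{1+a^2}\scalar{\partial\phi_i,\partial\phi_{i'}}+O\big(L^{-1/2}\sqrt{\log L}\big).
\]
Finally, $\frac1{4\pi}\nabla^2\phi_{i'}$ is the uniform probability measure on $\partial B(x_{i'},1/L)$ minus the one on $\partial B(x_{i'},L)$. The function $\phi_i$ is harmonic in the disc bounded by the first circle, and is $O(1/L)$ on the second. Hence
\[
\scalar{\partial\phi_i,\partial\phi_{i'}}=\frac1{4\pi}\int\nabla\phi_i\cdot\nabla\phi_{i'}=-\phi_i(x_{i'})+O(1/L)=2\log\frac L{|x_i-x_{i'}|}+O(1/L).
\]
This completes the proof. \qed

\section{The Lee--Yang property: proof of Theorem \ref{T:LY} and Corollary \ref{C:product}}\label{S:LY}

Here $s=\beta^2$. We first treat finitely many sites. Negative charges will be represented by holes, and the boundary of the domain by a reservoir of particles.

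\begin{lemma}\label{L:discreteLY}
Let $x_1,\dots,x_k$ be distinct points with signs $q_1,\dots,q_k$, and let $|\alpha|\le\pi/2$. For $S\subset\{1,\dots,k\}$, let $\Psi(S)$ be the correlation function \eqref{E:corr}, or \eqref{E:corr*}, of the signed points indexed by $S$. If all $\Re z_i>0$, then
\[
\sum_S\Psi(S)\prod_{i\in S}e^{i\alpha q_i}z_i\ne0.
\]
\end{lemma}

\begin{proof}
Let $I=\{i:q_i=-1\}$. We parametrise the set of occupied sites of a one-component gas as the symmetric difference $S\triangle I$, whose indicator at $i$ is $\one_I(i)+q_i\one_S(i)$. Expanding the product of two such indicators gives
\begin{equation}\label{E:holes}
|\Delta(x_{S\triangle I})|^s=b\prod_{i\in S}b_i\cdot W(S),\qquad W(S)=\prod_{\substack{i,j\in S\\i<j}}|x_i-x_j|^{sq_iq_j},
\end{equation}
with positive constants $b,b_i$ independent of $S$. Also $|S\triangle I|=|I|+Q(S)$, where $Q(S)=\sum_{i\in S}q_i$.

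\smallskip
\emph{The whole plane.} By \eqref{E:holes},
\[
Z_{|I|}\Big(\sum_iu_i\delta_{x_i}\Big)=b\prod_{i\in I}u_i\sum_{S:\,Q(S)=0}W(S)\prod_{i\in S}b_iu_i^{q_i}.
\]
By Theorem \ref{T:stable} and homogeneity, this is nonzero when all $\Re u_i>0$. The right half-plane is invariant under inversion, so we may take $u_i=(z_i/b_i)^{q_i}$. This is the claim for \eqref{E:corr*}.

\smallskip
\emph{Dirichlet boundary condition.} The conformal radii can be absorbed into the $z_i$, and the Green function is conformally invariant. So we may assume that $D=\D$. Let $\nu$ be the measure on the unit circle with density $\prod_{i\in I}|y-x_i|^{-s}$ with respect to $\ell$. If the gas has $M+|I|$ particles and occupies the sites $S\triangle I$, then $M-Q(S)$ particles lie on the circle. Hence, for $M\ge k$,
\begin{multline}\label{E:reservoir}
Z_{M+|I|}\Big(\zeta\nu+\sum_iu_i\delta_{x_i}\Big)\\
=b\,\zeta^M\prod_{i\in I}u_i\sum_SW(S)\,Z_{M-Q(S)}(\ell)\,\E_{M-Q(S)}\Big[e^{\sum_pF_S(\theta_p)}\Big]\prod_{i\in S}b_i\Big(\frac{u_i}\zeta\Big)^{q_i},
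\end{multline}
where $F_S(\theta)=s\sum_{i\in S}q_i\log|e^{i\theta}-x_i|$. This function has mean zero, and its $l$-th Fourier coefficient has modulus $\frac s{2l}|\sum_{i\in S}q_ix_i^l|$. By Lemma \ref{L:Szego},
\[
W(S)\,\E_{M-Q(S)}\Big[e^{\sum_pF_S(\theta_p)}\Big]\longrightarrow W(S)\prod_{i,j\in S}|1-x_i\bar x_j|^{-sq_iq_j/2}=\Psi(S).
\]
Put $\lambda_M=Z_{M-1}(\ell)/Z_M(\ell)$. By \eqref{E:Dyson} we have $\lambda_{M+1}/\lambda_M\to1$, so $Z_{M-Q}(\ell)/Z_M(\ell)\sim\lambda_M^Q$ for every fixed integer $Q$.

Suppose first that $|\alpha|<\pi/2$. Take $\zeta=e^{-i\alpha}$ and $u_i=\lambda_M^{-1}(z_i/b_i)^{q_i}$. These numbers have positive real part, so \eqref{E:reservoir} is nonzero. The sum in \eqref{E:reservoir}, divided by $Z_M(\ell)$, is a polynomial in the $z_i$ that converges to the one in the statement. The limit has constant term $1$, so Hurwitz's theorem applies. A second application of it gives the cases $\alpha=\pm\pi/2$.
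\end{proof}

\begin{proof}[Proof of Theorem \ref{T:LY}]
Let $A$ be a compact set of positive area, contained in the domain and containing the supports of the $f_j$. Let $\nu$ be the product of Lebesgue measure and counting measure on $A\times\{\pm1\}$, and put
\[
\varphi(x,+1)=e^{i\alpha}\sum_jz_jf_j(x),\qquad\varphi(x,-1)=e^{-i\alpha}\sum_jw_jf_j(x).
\]
Let $\Psi_N\ge0$ be the $N$-point correlation function, set to zero at coinciding points. The expectation in \eqref{E:LY} is the entire function
\[
L(z,w)=\sum_{N\ge0}\frac1{N!}\int\Psi_N\,\varphi^{\otimes N}\,d\nu^{\otimes N}.
\]
Define $L_M$ in the same way, with the sampled measure $\nu^{(M)}$ in place of $\nu$. Apply Lemma \ref{L:discreteLY} to those sample points at which some $f_j$ is nonzero. It shows that almost surely $L_M$ has no zeros when all $z_j,w_j$ have positive real part.

By Lemma \ref{L:sample}, each Taylor coefficient of $L_M$ converges in $L^1$ to that of $L$. On the polydisc of radius $R$, the $N$-th term of $L_M$ is bounded by its value for $\alpha=0$ and $z_j=w_j=R$. The expectation of this value is at most the corresponding term of $L$, and these terms are summable by \eqref{E:moments}. Hence $\E\sup|L_M-L|\to0$ on every polydisc, and along a subsequence $L_M\to L$ locally uniformly almost surely. Since $L(0,0)=1$, Hurwitz's theorem concludes the proof.
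\end{proof}

\begin{proof}[Proof of Corollary \ref{C:product}]
Let $P(z)$ be the series in the statement. Then $P(zw)=\E\exp(z\mu^*(f)+w\overline{\mu^*(f)})$, so by Theorem \ref{T:LY} all zeros of $P$ are real and negative. By \eqref{E:moments}, $P$ has order at most $(2-\beta^2/2)^{-1}<1$. The product formula is therefore Hadamard's factorisation. The coefficient of $z^N$ in the product is at most $(\sum\lambda_j)^N/N!$, and $\sum\lambda_j=\E|\mu^*(f)|^2$. This gives the moment bound.

Since $\Im\mu(f)$ is symmetric, $\E e^{t\Im\mu(f)}$ is an entire function of $t^2$. By the same argument it equals $\prod_j(1+\lambda_j't^2)$ with $\lambda_j'\ge0$ and $\sum\lambda_j'=\frac12\Var\Im\mu(f)$. The last bound follows.
\end{proof}

\section{Negative dependence: proof of Corollary \ref{C:NA}}\label{S:NA}

\begin{proof}[Proof of Corollary \ref{C:NA}]
(i) For finitely supported $\nu$, negative association follows from Theorem \ref{T:stable} and \cite[Theorem 4.9]{BBL}. For general $\nu$ and any bounded measurable $F$, Lemma \ref{L:sample} shows that the mean of $F$ under the gas with reference measure $\nu^{(M)}$ converges almost surely to $\E F(X_n^\nu)$. So the covariance inequality passes to the limit.

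The generating function of $X_n^\nu(A)$ is $Z_n(z\one_A\nu+\one_{A^c}\nu)/Z_n(\nu)$. It is stable and has nonnegative coefficients, so its roots are real and nonpositive. Hence it is a product of generating functions of Bernoulli variables.

(ii) By Strassen's theorem \cite{Str}, it is enough to compare the means of bounded increasing functions $F$. For $b\in\C$ consider the gas $X$ with $n+1$ points and reference measure $\nu+\delta_b$. Given $b\in X$, the other points have the law of $X_n^{|\cdot-b|^s\nu}$. Given $b\notin X$, they have the law of $X_{n+1}^\nu$. By (i), $F(X\setminus\{b\})$ and $\one_{\{b\in X\}}$ are negatively correlated. Therefore
\[
X_n^{|\cdot-b|^s\nu}\preceq X_{n+1}^\nu.
\]
As $b\to\infty$ the left-hand side converges to $X_n^\nu$ in total variation, so also $X_n^\nu\preceq X_{n+1}^\nu$. Factorising $p$ and iterating these two relations gives the claim.
\end{proof}

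In the rest of this section, reference measures are nonzero, absolutely continuous, and admissible for the numbers of particles involved. Define
\[
K_n^\nu(x)=\frac{Z_{n-1}(|\cdot-x|^s\nu)}{Z_n(\nu)},\qquad x\in\C.
\]
The intensity measure of $X_n^\nu$ is $K_n^\nu\,\nu$. The function $K_n^\nu$ is positive, continuous and subharmonic, and $K_n^{c\nu}=c^{-1}K_n^\nu$ for $c>0$. For $s=2$ it is the diagonal of the reproducing kernel of the polynomials of degree less than $n$. For compactly supported $\nu$ we put $K_\infty^\nu=\sup_nK_n^\nu$.

\begin{lemma}\label{L:K}
Let $0<s\le2$.
\begin{enumerate}
\item[(a)] If $\nu'\le\nu$, then $K_n^\nu\le K_n^{\nu'}$.
\item[(b)] On $\supp\nu$, the function $K_n^\nu$ is nondecreasing in $n$. If $\nu$ has compact support and $h$ is entire without zeros, then $|h|^sK_\infty^{|h|^s\nu}=K_\infty^\nu$ on $\supp\nu$.
\item[(c)] If $\nu$ is rotation invariant, then for all $r>0$,
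\[
\log\frac{K_n^\nu(r)}{K_n^\nu(0)}\ge s\int_0^r\big(\E X_n^\nu(B(0,t))-1\big)_+\frac{dt}t.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $x$. By Theorem \ref{T:stable}, the polynomial
\[
Z_n\big(\nu'+u(\nu-\nu')+t\delta_x\big)=P(u)+tQ(u)
\]
is stable in $(u,t)$. So $\Im(P(u)/Q(u))\ge0$ whenever $\Im u>0$ and $Q(u)\ne0$. On $[0,1]$ both $P$ and $Q$ are positive, and it follows that $(P/Q)'\ge0$ there. The values of $Q/P$ at $0$ and $1$ are $K_n^{\nu'}(x)$ and $K_n^\nu(x)$.

(b) Compare the intensities in Corollary \ref{C:NA}(ii). By continuity, $|p|^sK_n^{|p|^s\nu}\le K_{n+d}^\nu$ everywhere on $\supp\nu$. Taking $p=1$ gives the monotonicity. Taking for $p$ the Taylor polynomials of $h$ gives $|h|^sK_\infty^{|h|^s\nu}\le K_\infty^\nu$. The same inequality for $1/h$ and $|h|^s\nu$ is the reverse bound.

(c) Let $X=X_n^\nu$ and $Y=X_{n-1}^{|\cdot|^s\nu}$. By definition,
\[
\frac{K_n^\nu(x)}{K_n^\nu(0)}=\E\prod_{y\in Y}|1-x/y|^s.
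\]
Average over $|x|=r$ and use Jensen's inequality:
\[
\log\frac{K_n^\nu(r)}{K_n^\nu(0)}\ge s\,\E\sum_{y\in Y}\log_+\frac r{|y|}=s\int_0^r\E Y(B(0,t))\frac{dt}t.
\]
By Corollary \ref{C:NA}(ii), $Y$ can be obtained from $X$ by deleting one point. So $\E Y(B(0,t))\ge\E X(B(0,t))-1$.
\end{proof}

\section{Bulk universality: proof of Theorem \ref{T:univ}}\label{S:univ}

Let $\gamma_R$ be the restriction of $\gamma$ to $B(0,R)$. The first ingredient is a sharp local bound on the density, valid for any number of particles.

\begin{lemma}\label{L:upper}
For every $r>0$,
\[
\limsup_{R\to\infty}\ \sup_{|y|\le r}\gamma(y)K_\infty^{\gamma_R}(y)\le1.
\]
\end{lemma}

In the setting of Theorem \ref{T:univ}(ii), the rescaled gas $\sqrt{N\rho_*}(X_{N,V}-x_N)$ is $X_N^{w_N}$, where
\[
w_N(y)=\exp\Big(-\frac{sN}2V\big(x_N+y/\sqrt{N\rho_*}\big)\Big).
\]
The second ingredient is the existence of peak polynomials for this weight.

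\begin{lemma}\label{L:peak}
Fix $n\ge1$. For large $N$ there are polynomials $p_N$ of degree at most $N-n$ such that $|p_N|^sw_N\to\gamma$ in $L^1\big((1+|y|)^{sn}dy\big)$.
\end{lemma}

We will use the Taylor expansion
\begin{equation}\label{E:Taylor}
V(x)=2\Re H_N(x)+\big(\pi\rho_*+\eps_N(x)\big)|x-x_N|^2.
\end{equation}
Here $H_N$ is a holomorphic polynomial of degree at most two, and $\eps_N(x)\to0$ as $N\to\infty$ and $x\to x_*$. We deduce the theorem from the two lemmas before proving them.

\begin{proof}[Proof of Theorem \ref{T:univ}]
(i) The increasing coupling comes from Corollary \ref{C:NA}(ii) with $p=1$. By Lemmas \ref{L:K}(a) and \ref{L:upper}, the intensity of $X_n^\gamma$ satisfies
\begin{equation}\label{E:rho}
\rho_n:=\gamma K_n^\gamma\le1.
\end{equation}
So $\Gc_s$ is locally finite, and on each bounded set it coincides with $X_n^\gamma$ for all large $n$. It inherits invariance under the isometries fixing the origin.

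For $b\in\C$, the translate $X_n^\gamma+b$ is the gas with reference measure $|h|^s\gamma$, where $h(y)=e^{\pi\bar by}$. Let $h_d$ be the Taylor polynomial of $h$ of degree $d$. Then $X_n^{|h_d|^s\gamma}\preceq X_{n+d}^\gamma\preceq\Gc_s$. Since $|h_d(y)|\le e^{\pi|b||y|}$, the first process converges in total variation to $X_n^\gamma+b$ as $d\to\infty$. Letting $d\to\infty$ and then $n\to\infty$, we get $\E F(\Gc_s+b)\le\E F(\Gc_s)$ for every bounded, increasing and local $F$. The same holds with $-b$, so there is equality. Such functions determine the law, and hence $\Gc_s$ is stationary.

Let $\rho\le1$ be its intensity. By scaling, $Z_n(e^{-\lambda|y|^2}dy)$ is proportional to $\lambda^{-n-sn(n-1)/4}$. Differentiating at $\lambda=s\pi/2$ gives
\[
\int|y|^2\rho_n(y)\,dy=\frac{n(n-1)}{2\pi}+\frac{2n}{s\pi}.
\]
On the other hand $\rho_n\le\rho$ and $\int\rho_n=n$. Under these constraints the left-hand side is minimised by $\rho$ times the indicator of a centred disc, so it is at least $n^2/(2\pi\rho)$. Letting $n\to\infty$ gives $\rho\ge1$.

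(ii) Fix a bounded Borel set $A$ and a large $R$. By \eqref{E:Taylor}, $w_N=e^{o(1)}|h_N|^s\gamma$ uniformly on $B(0,R)$, where $h_N$ is entire without zeros. By Lemma \ref{L:K}(a) and (b), uniformly on $A$,
\[
w_NK_N^{w_N}\le e^{o(1)}\gamma\,|h_N|^sK_N^{|h_N|^s\gamma_R}\le e^{o(1)}\gamma K_\infty^{\gamma_R}.
\]
Letting $N\to\infty$ and then $R\to\infty$, Lemma \ref{L:upper} yields
\begin{equation}\label{E:meanupper}
\limsup_{N\to\infty}\E X_N^{w_N}(A)\le|A|.
\end{equation}

Now fix $n$, and let $Y_N$ be the gas with $n$ points and reference measure $|p_N|^sw_N$. By Lemma \ref{L:peak}, $Y_N\to X_n^\gamma$ in total variation. By Corollary \ref{C:NA}(ii), there is a coupling with $Y_N\subset X_N^{w_N}$. In this coupling the two sets differ on $A$ with probability at most $\E X_N^{w_N}(A)-\E Y_N(A)$. By \eqref{E:meanupper}, the upper limit of this quantity is at most $\int_A(1-\rho_n)$. Likewise, $X_n^\gamma$ and $\Gc_s$ differ on $A$ with probability at most $\int_A(1-\rho_n)$. Therefore
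\[
\limsup_{N\to\infty}d_{\mathrm{TV}}\big(X_N^{w_N}\cap A,\ \Gc_s\cap A\big)\le2\int_A(1-\rho_n).
\]
By (i), the right-hand side tends to $0$ as $n\to\infty$.
\end{proof}

\subsection{Proof of Lemma \ref{L:upper}}

\emph{Step 1: a bound that is not sharp.} Let $\nu$ be Lebesgue measure on the unit disc. We claim that $K_\infty^\nu(0)<\infty$.

Fix $n$ and write $K=K_n^\nu$. This function is radial and subharmonic, hence nondecreasing in the radius. Put $r_j=1-2^{-j}$ and $k_j=K(r_j)$ for $j\ge0$. For $t\ge r_j+2^{-j-2}$, the disc $B(0,t)$ contains an annulus of area at least $4^{-j-2}$ inside the unit disc on which $K\ge k_j$. Keeping only $t\in[r_j+2^{-j-2},r_{j+1}]$ in Lemma \ref{L:K}(c), we get
\[
\log\frac{k_{j+1}}{k_0}\ge s\,2^{-j-2}\big(4^{-j-2}k_j-1\big).
\]
If $k_j\ge16^jk_0$, the right-hand side is at least $s(2^jk_0/64-1)$. This exceeds $(j+1)\log16$ for all $j\ge0$ once $k_0$ is larger than some constant $C_s$. In that case $k_j\ge16^jk_0$ for all $j$ by induction, which is impossible since $K$ is continuous on $\C$. So $K_n^\nu(0)\le C_s$ for all $n$.

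\smallskip
\emph{Step 2: the sharp constant.} Put $k(R)=K_\infty^{\gamma_R}(0)$. By Lemma \ref{L:K}(a) and Step 1, $k$ is nonincreasing and is finite for $R\ge1$. Its limit $k_\infty$ is positive, since $k(R)\ge K_1^\gamma(0)$.

We have $\gamma(y+u)=|h(u)|^s\gamma(u)$ with $h(u)=e^{-\pi\bar yu-\pi|y|^2/2}$. So the translate of $\gamma_R$ by $-y$ lies between $|h|^s\gamma_{R-|y|}$ and $|h|^s\gamma_{R+|y|}$. Since $|h(0)|^s=\gamma(y)$, Lemma \ref{L:K}(a) and (b) give
\begin{equation}\label{E:sandwich}
k(R+|y|)\le\gamma(y)K_\infty^{\gamma_R}(y)\le k(R-|y|),\qquad|y|\le R-1.
\end{equation}
It remains to show that $k_\infty\le1$. Apply Lemma \ref{L:K}(c) to $\gamma_R$ with $r\le R-1$, and let $n\to\infty$ by monotone convergence. Using both sides of \eqref{E:sandwich},
\[
\log\frac{k(R-r)}{k(R)}+\frac{s\pi r^2}2\ge s\int_0^r(\pi k_\infty t^2-1)_+\frac{dt}t.
\]
As $R\to\infty$ the logarithm tends to $0$. Dividing by $r^2$ and letting $r\to\infty$ then gives $k_\infty\le1$. \qed

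\subsection{Proof of Lemma \ref{L:peak}}

This is the standard construction by $\bar\partial$-estimates. We use two classical facts. First, by \cite[Theorem I.1.3]{ST}, $\sigma_V$ has compact support, and for a suitable constant $c_V$ the subharmonic function
\[
\hat V(x)=c_V+2\int\log|x-y|\,\sigma_V(dy)
\]
satisfies $\hat V\le V$ almost everywhere, with equality almost everywhere on $\supp\sigma_V$. Note that $\hat V\le\log(1+|x|^2)+C$ and $V\ge\log(1+|x|^2)-C$. Second, by \cite[Theorem 4.4.2]{Hor}, if $\psi$ is subharmonic on $\C$ and $g\in L^2(e^{-\psi})$, then $\bar\partial v=g$ has a solution with
\[
\int|v|^2e^{-\psi}(1+|x|^2)^{-2}\le\int|g|^2e^{-\psi}.
\]

Choose $\delta>0$ such that, for large $N$, the disc $B(x_N,2\delta)$ lies in $\supp\sigma_V$ and $|\eps_N|\le\pi\rho_*/2$ on it. Let $\chi:\C\to[0,1]$ be smooth, equal to $1$ on $B(0,\delta)$ and supported in $B(0,2\delta)$. Put $u_N(x)=\chi(x-x_N)e^{NH_N(x)}$. In the variable $y=\sqrt{N\rho_*}(x-x_N)$, the expansion \eqref{E:Taylor} gives
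\begin{equation}\label{E:u}
|u_N|e^{-NV/2}\le e^{-\pi|y|^2/4}\qquad\text{and}\qquad|u_N|e^{-NV/2}\to e^{-\pi|y|^2/2}\ \text{ pointwise}.
\end{equation}

Fix a large integer $m\ge n$ and take $\psi=(N-m)\hat V$. The function $\bar\partial u_N$ is supported in $\{\delta\le|x-x_N|\le2\delta\}$, where $\hat V=V$ almost everywhere and $V$ is bounded. So $\int|\bar\partial u_N|^2e^{-\psi}\le Ce^{-cN}$. Hence there is $v_N$ such that $p_N=u_N-v_N$ is entire and
\[
\int|v_N|^2e^{-(N-m)\hat V}(1+|x|^2)^{-2}\,dx\le Ce^{-cN}.
\]
By the upper bound on $\hat V$, the function $|p_N|^2(1+|x|^2)^{-(N-m)-2}$ is integrable. Thus $p_N$ is a polynomial of degree at most $N-m$.

Since $\hat V\le V$, the last display also holds with $V$ in place of $\hat V$. If $m$ is large enough, the function $e^{-smV/2}(1+|x|^2)^s(1+|x|)^{sn}$ is bounded and integrable. H\"older's inequality with exponent $2/s$ then gives
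\[
\int|v_N|^se^{-sNV/2}(1+|x|)^{sn}\,dx\le Ce^{-csN/2}.
\]
Passing to the variable $y$ costs only a power of $N$. Together with \eqref{E:u} and dominated convergence, this shows that $|p_N|e^{-NV/2}\to e^{-\pi|y|^2/2}$ in $L^s((1+|y|)^{sn}dy)$. Hence the $s$-th powers converge in $L^1$ of the same measure. Regarding $p_N$ as a polynomial in $y$ proves the lemma. \qed

\section{The perimeter law: proof of Theorem \ref{T:number}}\label{S:number}

Write $X_n=X_n^\gamma$. By Corollary \ref{C:NA}(i) and \eqref{E:rho}, $X_n(A)$ is a sum of independent Bernoulli variables with mean at most $|A|$. Hence
\begin{equation}\label{E:expmoment}
\E e^{X_n(A)}\le e^{(e-1)|A|}.
\end{equation}
So whenever counts converge in law below, their moments converge too.

\medskip
\textbf{Sum rules for finite $n$.} Given a point at $x$, the rest of $X_n$ has the law of $X_{n-1}^{|\cdot-x|^s\gamma}$, which is dominated by $X_n$. The two-point function of $X_n$ can therefore be written as $\rho_n(x)\rho_n(y)-\kappa_n(x,y)$, with $\kappa_n$ symmetric and
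\[
0\le\kappa_n\le1,\qquad\int\kappa_n(x,y)\,dy=\rho_n(x).
\]
It follows that
\[
\Var\sum_{x\in X_n}f(x)=\frac12\iint|f(x)-f(y)|^2\kappa_n(x,y)\,dx\,dy.
\]
Take $f(x)=x$. The Vandermonde determinant is translation invariant, so the centre of mass decouples: $\sum_{x\in X_n}x$ is a centred complex Gaussian with second moment $2n/(s\pi)$. Thus
\[
\bar\kappa_n(u):=\frac1n\int\kappa_n(x,x+u)\,dx
\]
is a probability density with
\begin{equation}\label{E:second}
\int|u|^2\bar\kappa_n(u)\,du=\frac4{s\pi}.
\end{equation}

\medskip
\textbf{The two-point function of $\Gc_s$.} For bounded Borel sets $A,B$ we have
\[
\iint_{A\times B}\kappa_n=\E X_n(A\cap B)-\Cov(X_n(A),X_n(B)).
\]
The right-hand side converges, so $\kappa_n$ converges weak-$*$ in $L^\infty(\C^2)$. By isometry invariance of $\Gc_s$, the limit has the form $\kappa(x-y)$ with $\kappa$ radial and $0\le\kappa\le1$, and
\begin{equation}\label{E:cov}
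\Cov(\Gc_s(A),\Gc_s(B))=|A\cap B|-\iint_{A\times B}\kappa(x-y)\,dx\,dy.
\end{equation}

We claim that $\bar\kappa_n\to\kappa$ vaguely. Let $\varphi$ be continuous with compact support. For $b\in\C$ put $Q_b=\sqrt n\,b+[0,1]^2$ and
\[
I_n(b)=\int_{Q_b}\int\varphi(u)\kappa_n(x,x+u)\,du\,dx,\qquad J_n(b)=\int_{Q_b}\rho_n.
\]
Then $\int I_n=\int\varphi\bar\kappa_n$ and $\int J_n=1$, while $|I_n|\le\|\varphi\|_\infty J_n$ and $J_n\le1$.

For $V(x)=\pi|x|^2$ we have $X_n=\sqrt n\,X_{n,V}$ in law, and the bulk is the open centred disc $\Sigma$ of area $1$. By Theorem \ref{T:univ}(ii) and \eqref{E:expmoment}, $I_n(b)\to\int\varphi\kappa$ and $J_n(b)\to1$ for every $b\in\Sigma$. In particular the integral of $J_n$ over the complement of $\Sigma$ tends to $0$. The claim follows by dominated convergence. By \eqref{E:second} the densities $\bar\kappa_n$ are tight, so $\int\kappa=1$ and $\int|u|^2\kappa\le4/(s\pi)$.

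\medskip
\textbf{Variance and Gaussian limit.} Since $\int\kappa=1$, formula \eqref{E:cov} gives
\[
\Var\Gc_s(R\Omega)=\int\kappa(u)\,\big|R\Omega\setminus(R\Omega+u)\big|\,du.
\]
Let $\mathbf n$ be the unit normal to $\partial\Omega$. The ratio $|R\Omega\setminus(R\Omega+u)|/R$ is at most $\frac12|u|\Per(\Omega)$, and it converges to $\frac12\int_{\partial\Omega}|u\cdot\mathbf n|$. The average of $|u\cdot\mathbf n|$ over the direction of $u$ is $2|u|/\pi$. Dominated convergence now gives the stated limit. It is positive because $\kappa$ is a probability density.

By the Berry--Esseen theorem, a standardised sum of independent Bernoulli variables with variance $v$ is within $Cv^{-1/2}$ of a standard Gaussian in Kolmogorov distance. Apply this to $X_n(R\Omega)$ and let $n\to\infty$. This gives the bound $O(R^{-1/2})$.

\medskip
\textbf{Mixing.} Let $f,g\ge0$ be bounded and supported in disjoint bounded sets $A,B$. Put
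\[
F=1-e^{-\sum_{x\in\Gc_s}f(x)},\qquad\tilde F=\|f\|_\infty\Gc_s(A),
\]
and define $G,\tilde G$ in the same way from $g$ and $B$. The functions $F$, $\tilde F-F$, $G$ and $\tilde G-G$ are increasing. Negative association passes from $X_n$ to $\Gc_s$ for these functions, by truncation and \eqref{E:expmoment}. Hence
\[
\Cov(\tilde F,\tilde G)\le\Cov(\tilde F,G)\le\Cov(F,G)\le0.
\]
If $g$ and $B$ are translated to infinity, the left-hand side tends to $0$ by \eqref{E:cov}, because $\kappa$ is integrable. So the Laplace functional of $\Gc_s$ factorises asymptotically, which is equivalent to mixing \cite[Section 12.3]{DVJ}. This completes the proof of Theorem \ref{T:number}. \qed

\end{document}
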